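# Nonparametric mixture MLEs are minimax optimal in every norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** The accuracy of the nonparametric MLE of a mixing distribution has so far been studied one loss at a time: Wasserstein, Gaussian-smoothed Wasserstein, Hellinger. We show that a single theorem covers all norms. In Gaussian location mixtures and Poisson-type mixtures on a bounded interval, the plug-in MLE is minimax, up to a constant, for every affine function of the mixing distribution with values in any normed space. The constant does not depend on the function, the norm or the sample size. We also prove a local version, and show that for real linear functionals the MLE attains the two-point lower bound at the true distribution. As an application, we find the minimax rate $n^{-1/2}(\log n/\log\log n)^{1/4}$ for estimating a Gaussian mixture in total variation. The key step shows that the MLE equals a linear statistic plus a remainder of parametric size, although the dimension of that statistic may grow with $n$.

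## 1 Introduction

Suppose that $X_1,\dots,X_n$ are drawn independently from
$$h_Q(x)=\int_\Theta f(x\mid\theta)\,dQ(\theta).\tag{1.1}$$
The kernel $f$ is known, and $Q$ is an unknown member of the set $\mathcal P$ of probability measures on a compact interval $\Theta$. The nonparametric MLE $\hat Q$ (Kiefer and Wolfowitz, 1956) is any measurable maximizer over $\mathcal P$ of $\ell_n(Q)=\sum_i\log h_Q(X_i)$. We consider two models.

- **(G)** $\Theta=[-\theta_*,\theta_*]$ and $f(x\mid\theta)=\phi(x-\theta)$, where $\phi$ is the standard normal density.
- **(P)** $\Theta=[0,\theta_*]$ and $f(x\mid\theta)=g(\theta)w(x)\theta^x$ for $x=0,1,\dots$, where $0<(x+1)w(x+1)\le Bw(x)$ for a constant $B$.

Model (P) contains the Poisson kernel and the Conway–Maxwell–Poisson kernels $w(x)=(x!)^{-\nu}$, $\nu\ge1$.

How well $Q$ can be estimated depends heavily on the loss. For Poisson mixtures, Miao et al. (2024) showed that the minimax rate in the Wasserstein distance $W_1$ is $\log\log n/\log n$ and that $\hat Q$ attains it. Han, Miao and Shen (2023), the starting point of this paper, found that the rate becomes polynomial under the Gaussian-smoothed distance $W_1^\sigma$ of Goldfeld et al. (2020). Teh and Polyanskiy (2023) improved their bound to $n^{-1/4+o(1)}$, and Lim and Han (2024) improved it to $n^{-1/2+o(1)}$.

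A parallel line of work concerns the Hellinger loss in Gaussian mixtures. It runs from Ghosal and van der Vaart (2001) to the exact minimax rate (Chen and Wu, 2026) and the optimality of the MLE (Hundrieser and Manole, 2026). Zhang and Volgushev (2026) obtained parametric rates when $Q$ is finitely supported.

The estimator is the same in all of these results, and it takes no account of the loss. One would like to know for which losses it is optimal. We prove that, in both models,
$$\sup_{Q\in\mathcal P}\mathbb E\|\Psi(\hat Q)-\Psi(Q)\|\le C\,\inf_{\tilde\Psi}\sup_{Q\in\mathcal P}\mathbb E\|\tilde\Psi-\Psi(Q)\|\tag{1.2}$$
for every $n$ and **every affine map $\Psi$ from $\mathcal P$ into a normed space**, with $C$ depending only on the model. Thus any uniform risk bound proved for any estimator, however closely tuned to the loss, also holds for the MLE.

Hellinger bounds cannot give (1.2). They place $\hat Q$ in a ball whose radius exceeds $n^{-1/2}$ by a diverging factor, and they say nothing about the direction of the error. We show that all but a bounded part of the error is a projection of the sampling noise. The proof describes the set of mixtures near $Q$ by means of quadrature and a division inequality for analytic functions.

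**Notation.** For a finite signed measure $\gamma$ on $\Theta$, define $h_\gamma$ by (1.1) and let $|\gamma|$ be its variation measure. Inequalities between measures hold setwise. For $R\in\mathcal P$ put
$$\|\gamma\|_R^2=n\int h_\gamma^2/h_R,\qquad\text{so that}\qquad\|Q'-Q\|_Q^2=n\chi^2(h_{Q'}\|h_Q).$$
For a random variable $Y$, $\|Y\|_p=(\mathbb E|Y|^p)^{1/p}$. The empirical average is $\mathbb E_n$, and $|\Theta|$ is the length of $\Theta$. We take $n\ge3$ and write $\kappa_n=\log n/\log\log n$. Positive constants $c,C$ depend only on the model, $C_p$ depends also on $p$, and their values may change between occurrences.

**Paper organization.** Section 2 describes the losses and benchmarks, and Section 3 states the results. Section 4 contains the main proofs and Section 5 the auxiliary lemmas.

## 2 Preliminaries

### 2.1 Losses

An affine map $\Psi$ from $\mathcal P$ into a normed space defines a seminorm on signed measures of total mass zero, through $\|Q'-Q\|_\Psi=\|\Psi(Q')-\Psi(Q)\|$. All losses are assumed measurable. Examples are:

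- $W_1^\sigma(Q',Q)=W_1(Q'*N(0,\sigma^2),Q*N(0,\sigma^2))$ for $\sigma\ge0$, which is an $L^1$ distance between distribution functions;
- any integral probability metric $\sup_{\psi\in\mathcal F}|\int\psi\,d(Q'-Q)|$, including a single linear functional;
- any norm of $h_{Q'}-h_Q$, such as total variation or a Sobolev norm.

### 2.2 Benchmarks

For $\mathcal S\subset\mathcal P$ let
$$\mathfrak M_n(\Psi,\mathcal S)=\inf_{\tilde\Psi}\sup_{Q\in\mathcal S}\mathbb E_Q\|\tilde\Psi-\Psi(Q)\|.$$
The infimum is over all estimators, which may depend on $\Psi$ and $\mathcal S$. For local statements we use
$$\mathcal N_n(Q)=\{Q'\in\mathcal P:\chi^2(h_{Q'}\|h_Q)\le\kappa_n/n\}.$$
In model (G), $\kappa_n/n$ is the minimax squared Hellinger rate.

A bounded Borel function $\psi$ on $\Theta$ has a finer benchmark, the local modulus
$$\mathfrak m_n(\psi,Q)=\sup\Big\{\Big|\int\psi\,d(Q'-Q)\Big|:Q'\in\mathcal P,\ \chi^2(h_{Q'}\|h_Q)\le1/n\Big\}.$$
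By Le Cam's method, there is an alternative $Q'$ such that every estimator has risk at least $c\,\mathfrak m_n(\psi,Q)$ at $Q$ or at $Q'$. Cai and Low (2015) use this type of benchmark for convex functions. Global moduli are known to be attained in convex models by estimators built for the given functional (Donoho and Liu, 1991; Polyanskiy and Wu, 2019). Using one likelihood maximizer for all functionals is closer in spirit to the work of Acharya et al. (2017) on symmetric properties of discrete distributions.

## 3 Main results

**Theorem 3.1 (Minimaxity in every norm).** *In models (G) and (P), for every $p\ge1$, every $n$ and every affine $\Psi$,*
$$\sup_{Q\in\mathcal P}\big(\mathbb E_Q\|\hat Q-Q\|_\Psi^p\big)^{1/p}\le C_p\,\mathfrak M_n(\Psi,\mathcal P).$$

In particular, $\hat Q$ is minimax in $W_1^\sigma$ for all $\sigma\ge0$ at once, with a constant free of $\sigma$.

The next two theorems hold for every $Q\in\mathcal P$ in model (G). In model (P) they hold for every $Q$ with $\int\theta\,dQ\ge\theta_0>0$, and the constants then depend also on $\theta_0$.

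**Theorem 3.2 (Local minimaxity).** *For every $p\ge1$, every $n$ and every affine $\Psi$,*
$$\big(\mathbb E_Q\|\hat Q-Q\|_\Psi^p\big)^{1/p}\le C_p\,\mathfrak M_n(\Psi,\mathcal N_n(Q)).$$

**Theorem 3.3 (Linear functionals).** *For every $p\ge1$, every $n$ and every bounded Borel $\psi$,*
$$\Big\|\int\psi\,d(\hat Q-Q)\Big\|_p\le C_p\,\mathfrak m_n(\psi,Q).$$
*Moreover, $\chi^2(\mathbb Eh_{\hat Q}\,\|\,h_Q)\le C/n$.*

**Remark 3.1.** If $\psi(\theta)=\int b(x)f(x\mid\theta)$, then $\mathfrak m_n(\psi,Q)^2\le\operatorname{Var}b(X_1)/n$. So the MLE is within a constant of the sample mean for every square-integrable $b$. Lambert and Tierney (1984) proved root-$n$ limit theorems for fitted Poisson probabilities under conditions on the shape of $Q$. No such conditions are needed here.

The theorems also yield new rates. We know of no earlier determination of the following one, by any estimator. For $q=1$ it shows that the total variation rate is strictly faster than the Hellinger rate $(\kappa_n/n)^{1/2}$; see Jung and Gao (2026) for general comparisons of these two distances.

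**Corollary 3.1.** *In model (G), for each $1\le q<\infty$,*
$$\inf_{\tilde h}\sup_{Q}\mathbb E\|\tilde h-h_Q\|_{L^q(\mathbb R)}\asymp\sup_Q\mathbb E\|h_{\hat Q}-h_Q\|_{L^q(\mathbb R)}\asymp\frac1{\sqrt n}\Big(\frac{\log n}{\log\log n}\Big)^{1/4}.$$

**Remark 3.2.** We do not treat kernels with a finite radius of convergence, such as the negative binomial, nor unbounded or multivariate $\Theta$.

All these results rest on an expansion of $\hat Q$. Call $Z=\sum_i\xi(X_i)$, with values in a finite-dimensional Euclidean space, a *standard sum* if
$$\mathbb E\xi=0,\qquad\operatorname{Cov}Z\preceq I,\qquad n\,\mathbb E\|\xi\|^p\le C_p\quad(p\ge3).$$
Orthogonal projections preserve this property.

**Proposition 3.1 (Expansion of the MLE).** *Either let $Q$ be as in Theorem 3.2 and $R=Q$, or let $Q$ be arbitrary in model (P) and $R=\delta_{\theta_*}$. There is a constant $L_0$ such that, for every $L\ge L_0$, there exist:*

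- *a deterministic $Q^\circ\in\mathcal P$;*
- *a Euclidean space $(T,\|\cdot\|)$ of zero-mass signed measures, with $\dim T\le C\kappa_n$;*
- *a standard sum $Z_T$ in $T$;*
- *an event $\mathcal A_L$ with $\mathbb P(\mathcal A_L^c)\le C_pL^{-p}$ for all $p$.*

*With $D=CL^{20}$, they satisfy:*

1. *$\|Q^\circ-Q\|_R\le D$, and $\|\gamma\|_R\le D\|\gamma\|$ for $\gamma\in T$.*
2. *A standard Gaussian $\Gamma$ in $T$ satisfies $|\Gamma|\le Q^\circ/2$ with probability at least $0.995$.*
3. *On $\mathcal A_L$, the measure $\tilde Q=Q^\circ+Z_T$ lies in $\mathcal P$, $\|Z_T\|\le L\sqrt{\kappa_n}$, and $\|\hat Q-\tilde Q\|_R\le D$.*

The point is that $D$ does not depend on $n$ or $\dim T$. In the decomposition
$$\hat Q-Q=(Q^\circ-Q)+Z_T+(\hat Q-\tilde Q),\tag{3.1}$$
the outer terms are differences between mixtures that the data cannot reliably tell apart. The middle term is noise along directions in which a Gaussian prior fits inside the model. No estimator can avoid either kind of error, whatever the norm.

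## 4 Proofs

### 4.1 Proofs of Theorems 3.1–3.3

**Proof of Theorems 3.1 and 3.2.** For Theorem 3.2 take $R=Q$ and $\mathcal S=\mathcal N_n(Q)$. This also gives Theorem 3.1 in model (G). For Theorem 3.1 in model (P), take $R=\delta_{\theta_*}$ and $\mathcal S=\mathcal P$. Write $\mathfrak M=\mathfrak M_n(\Psi,\mathcal S)$.

**Step 1.** Fix $L\ge L_0$. Put $\tau=c/(LD)$ with $c$ small, and $Q'_\tau=(1-\tau)R+\tau Q'$ for $Q'\in\mathcal P$. Since $h_{Q'_\tau}\ge h_R/2$, we have $\|\cdot\|_{Q'_\tau}\le\sqrt2\|\cdot\|_R$.

On $\mathcal A_L$, the measures $Q,Q^\circ,\tilde Q,\hat Q$ lie within $3LD\sqrt{\kappa_n}$ of $Q$ in $\|\cdot\|_R$. Their images under $Q'\mapsto Q'_\tau$ therefore belong to $\mathcal S$. Lemma 5.2(a), applied to the images of the pairs $(Q,Q^\circ)$ and $(\tilde Q,\hat Q)$, gives
$$\|Q^\circ-Q\|_\Psi+\|\hat Q-\tilde Q\|_\Psi\le C\mathfrak M/\tau\quad\text{on }\mathcal A_L.$$

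**Step 2.** With probability at least $0.99$, both $|\Gamma|\le Q^\circ/2$ and $\|\Gamma\|\le C\sqrt{\kappa_n}$. In that case $|\tau\Gamma|\le Q^\circ_\tau/2$ and $Q^\circ_\tau+\tau\Gamma\in\mathcal S$. Also $\|\tau\gamma\|_{Q^\circ_\tau}\le\|\gamma\|$ on $T$. Lemma 5.2(b) gives $\mathbb E\|\Gamma\|_\Psi\le C\mathfrak M/\tau$. By Lemma 5.1 and (3.1), the loss $Y=\|\hat Q-Q\|_\Psi$ satisfies
$$\|Y1_{\mathcal A_L}\|_{2p}\le C_pL^{21}\mathfrak M.$$

**Step 3.** Let $L_j=2^jL_0$. Almost surely some $\mathcal A_{L_j}$ occurs. Splitting according to the first such $j$,
$$\|Y\|_p\le\|Y1_{\mathcal A_{L_0}}\|_{p}+\sum_{j\ge1}\|Y1_{\mathcal A_{L_j}}\|_{2p}\,\mathbb P(\mathcal A_{L_{j-1}}^c)^{1/(2p)}\le C_p\mathfrak M.\qquad\square$$

**Proof of Theorem 3.3.** Let $l$ be a linear functional with $|l(\gamma)|\le\|\gamma\|_Q$. By (3.1) and Lemma 5.1, $\|l(\hat Q-Q)1_{\mathcal A_L}\|_q\le C_qD$ for every $q$. The summation in Step 3 then gives $\|l(\hat Q-Q)\|_q\le C_q$.

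For an event $E$ of positive probability, let $Q_E=\mathbb E[\hat Q\mid E]\in\mathcal P$. Hölder's inequality and a supremum over $l$ give
$$\|Q_E-Q\|_Q\le C_q\,\mathbb P(E)^{-1/q}.$$
Taking $E$ to be the whole space proves the bias bound.

Now take $E=\{\pm\int\psi\,d(\hat Q-Q)>t\}$. The measure $Q+(Q_E-Q)/\max(1,\|Q_E-Q\|_Q)$ competes in the definition of $\mathfrak m_n$. Hence $t\le C_q\mathbb P(E)^{-1/q}\mathfrak m_n(\psi,Q)$. Choose $q=p+1$ and integrate the resulting tail bound. $\square$

### 4.2 The set of mixtures near $Q$

Fix $Q$ and put $\lambda=nh_Q$. We choose a weight $V$ on the sample space. In model (G), $V=\lambda$. In model (P), write
$$\bar\theta=\int\theta\,dQ,\qquad\bar h=f(\cdot\mid\theta_*),\qquad C_0=g(0)/g(\theta_*).$$
Assume $\bar\theta>0$, and let $V$ be any sequence with
$$\lambda\le V\le C_0n\bar h,\qquad\frac{V(x+1)}{w(x+1)}\ge\frac{\bar\theta}{C_0}\,\frac{V(x)}{w(x)}.\tag{4.1}$$

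Let $\mathcal H=L^2(1/V)$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. We identify a signed measure $\gamma$ with $nh_\gamma\in\mathcal H$. We also identify each $F\in\mathcal H$ with the analytic function $F(\theta)=\langle F,\delta_\theta\rangle$, which determines it. Thus $\langle F,\gamma\rangle=\int F\,d\gamma$, and
$$\|Q\|\le\sqrt n,\qquad|\gamma(\Theta)|\le C\|\gamma\|/\sqrt n.\tag{4.2}$$

Below, $\omega$ and $\pi$ are monic polynomials in $z$ with all roots in $\Theta$. Zeros are counted in $\Theta$, with multiplicity. Let $\mathcal H_\omega$ consist of the functions in $\mathcal H$ divisible by $\omega$. Let $P_\omega$ be the orthogonal projection onto $\mathcal H_\omega$, and let $T_\omega=\mathcal H_\omega^\perp$. Put $A=1/(100|\Theta|)$.

Lemma 5.4 gives the following properties. Here $K\ge2$ is an even integer, with $K\le C$ in (G) and $K\le C/\bar\theta$ in (P).

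- **(H1)** $\dim T_\omega=\deg\omega$, and a nonzero element of $T_\omega$ has fewer than $\deg\omega$ zeros.
- **(H2)** If $F$ has at least $K$ zeros and $t$ is one of them, then $F/(z-t)\in\mathcal H$ and $\|F/(z-t)\|\le A\|F\|$.
- **(H3)** For some $k_1\le C\kappa_n$, every $F\in\mathcal H_{z^{2k_1}}$ satisfies $\int|F|\,dQ\le\|F\|$.

**Proposition 4.1.** *For $1\le L\le c\sqrt n$ there exist $Q^\circ\in\mathcal P$, a space $T$ of zero-mass signed measures with orthogonal projection $P_T$, and a seminorm $M$ on $\mathcal H$, such that:*

1. *$Q^\circ\ge Q/4$, $\|Q^\circ-Q\|\le CL$ and $\dim T\le C\kappa_n$.*
2. *$\|M(Z)\|_p\le C\sup_{\|b\|\le1}\|\langle Z,b\rangle\|_p$ for every random $Z\in\mathcal H$ and $p\ge2$.*
3. *$|P_TZ|\le L^{-1}M(Z)\,Q^\circ$ for every $Z\in\mathcal H$.*
4. *If $M(Z)\le L$, then $\tilde Q=Q^\circ+P_TZ\in\mathcal P$ and, for all $Q'\in\mathcal P$,*
$$\langle Z-P_TZ,\,Q'-\tilde Q\rangle\le C\sqrt K\,M(Z)\,(L+\|Q'-\tilde Q\|).$$

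**Proof.** Step 1 uses the iteration of Hitt (1988) for spaces that admit division. Step 3 adapts the Markov–Krein extremal principle (Karlin and Studden, 1966).

**Step 1. One function dominates $\mathcal H_\omega$.** Let $\deg\omega\ge K$, and let $U_\omega$ be a unit vector spanning $\mathcal H_\omega\ominus\mathcal H_{z\omega}$. By (H2), the operator
$$SF=(F-\langle F,U_\omega\rangle U_\omega)/z$$
maps $\mathcal H_\omega$ into itself and has norm at most $A$. Iterate the identity $F=\langle F,U_\omega\rangle U_\omega+zSF$. At $\theta\in\Theta$, the remainder after $j$ steps is at most $100^{-j}\|F\|\|\delta_\theta\|$. With $a_j=(S^*)^jU_\omega$, we obtain
$$P_\omega\delta_\theta=U_\omega(\theta)\sum_{j\ge0}\theta^ja_j,\qquad a_0=U_\omega,\qquad\|a_j\|\le A^j.\tag{4.3}$$
In particular,
$$|F|\le1.02\,\|F\|\,|U_\omega|\quad\text{on }\Theta,\qquad F\in\mathcal H_\omega.\tag{4.4}$$
The function $q_\omega=U_\omega/\omega$ has no zero $t\in\Theta$. Otherwise (4.4) would give $\mathcal H_\omega=\mathcal H_{(z-t)\omega}$, contrary to (H1). We choose the sign so that $q_\omega>0$.

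For $k\ge K/2$ and a positive measure $\mu$, put
$$\rho_k(\mu)=\inf_{\deg\pi=k}\int U_{\pi^2}\,d\mu,\qquad\rho_k=\rho_k(Q).$$
Apply (H2) and (4.4) to $U_{(z-t)^2\pi^2}/(z-t)\in\mathcal H_{\pi^2}$. This gives $U_{(z-t)^2\pi^2}\le U_{\pi^2}/50$, so $\rho_{k+1}\le\rho_k/50$.

Let $k\ge K/2$ be the least integer with $\rho_k\le160L$. By (H3), $k\le\max(k_1,K/2)$.

**Step 2. The case $k=K/2$.** Take $T=\{0\}$ and $Q^\circ=Q$. Choose $\pi$ of degree $k$ such that $U=U_{\pi^2}$ has $\int U\,dQ\le161L$. For $\Delta=Q'-Q$,
$$\int U\,d|\Delta|\le\int U\,d(Q'+Q)\le\|\Delta\|+CL.$$
The projection $P'=I-P_{\pi^2}$ has rank $K$. By (4.3) with $\omega=\pi^2$,
$$\langle Z,\Delta\rangle\le\|P'Z\|\,\|\Delta\|+(\|\Delta\|+CL)\sum_j|\Theta|^j|\langle Z,a_j\rangle|.$$
All four claims hold with $M(Z)=K^{-1/2}\|P'Z\|+\sum_j|\Theta|^j|\langle Z,a_j\rangle|$.

From now on $k>K/2$, so that $\rho_{k-1}>160L$.

**Step 3. Quadrature.** Choose $\pi_0$ of degree $k$ such that $U=U_{\pi_0^2}$ has $\int U\,dQ\le\rho_k+L$. Minimize $\int U\,d\mu$ over positive measures $\mu$ with $\mu-Q\perp T_{\pi_0^2}$. The space $T_{\pi_0^2}$ contains a strictly positive function, namely $\theta\mapsto\langle\delta_t,\delta_\theta\rangle$ for a root $t$. So the constraint set is weakly compact and a minimizer $\mu$ exists. By (4.3),
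$$\|\mu-Q\|=\|P_{\pi_0^2}(\mu-Q)\|\le2\int U\,d(\mu+Q)\le4(\rho_k+L)\le\min(CL,\rho_{k-1}/2).\tag{4.5}$$

We claim that $\mu$ has at most $k$ atoms. Project onto $T'=T_{z\pi_0^2}=T_{\pi_0^2}\oplus\mathbb RU$. By minimality, the image of the ray $\{\mu-sU:s>0\}$ is disjoint from the image of the cone of positive measures. Separating these two convex sets gives a nonzero $F\in T'$ with
$$F\ge0\text{ on }\Theta,\qquad\int F\,d\mu=0,\qquad\langle F,U\rangle\ge0.$$
By (H1), $F$ has at most $2k$ zeros, and its interior zeros are multiple. So it has at most $k$ distinct zeros, unless its zeros are the two endpoints and $k-1$ double interior points.

Suppose this exception occurs. Let $\omega_1$ be the monic polynomial with these $2k$ zeros, so that $\omega_1\le0$ on $\Theta$. By (H1), $F\notin T_{\pi_0^2}$, so we may normalize $\langle F,U\rangle=1$. Join $\omega_0=\pi_0^2$ to $\omega_1$ by a path $\omega_s$ of monic polynomials of degree $2k$ with roots in $\Theta$.

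By (H1), there is a unique $F_s\in U+T_{\pi_0^2}$ divisible by $\omega_s$, and $F_s/\omega_s$ has no zero. This quotient is continuous in $(s,\theta)$, because divided differences are continuous in their nodes. It is positive at $s=0$, hence also at $s=1$. Thus $F=F_1\le0$, a contradiction. This proves the claim.

Each $U_{\pi^2}$ is a unit vector, so (4.5) gives
$$\rho_{k-1}(\mu)\ge\rho_{k-1}/2>80L.\tag{4.6}$$
Hence $\mu$ has exactly $k$ atoms $t_1<\dots<t_k$, with weights $\mu_i>0$.

**Step 4. Interlacing nodes.** Put $\pi=\prod_i(z-t_i)$, $\pi_1=\pi/(z-t_1)$ and $q=q_{\pi_1^2}$. Define
$$c_i=\frac r{\mu_i\,q(t_i)\,\pi'(t_i)^2},\qquad\pi_2=\pi\sum_i\frac{c_i}{z-t_i},$$
where $r>0$ is chosen so that $\sum_ic_i=1$. Then $\pi_2$ is monic of degree $k-1$, with one root in each interval $(t_i,t_{i+1})$. Since $\pi_2(t_i)=c_i\pi'(t_i)$, we have $\int\pi_2^2q\,d\mu=r$. Also
$$\frac{\pi_2}{\pi_1}=1+\sum_{i\ge2}\frac{\beta_i}{z-t_i},\qquad\beta_i=c_i(t_i-t_1)>0,\qquad\sum_i\beta_i\le|\Theta|.\tag{4.7}$$
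By interlacing, the residues of $\pi_1/\pi_2$ have a common sign, and their sum is $-\sum_i\beta_i$.

Consider functions with at least $K$ zeros. By (H2), multiplication by $\pi_2/\pi_1$ has norm at most $1.01$ on those divisible by $\pi_1$. The same holds with $\pi_1$ and $\pi_2$ exchanged. Together with (4.4), this shows that $q_{\pi_1\pi_2}$ is within a factor $2$ of both $q_{\pi_1^2}$ and $q_{\pi_2^2}$. By (4.6),
$$r\ge\tfrac14\int U_{\pi_2^2}\,d\mu>20L.$$

Let $\omega=\pi\pi_2$. It has $2k-1$ simple roots, so $T_\omega$ is the space of signed measures on them. Put $U_*=U_{\pi_1\pi_2}$. For each root $t$ of $\omega$ define
$$F_t=\frac{\omega\,q_{\pi_1\pi_2}}{z-t}=U_*+(t-t_1)\frac{U_*}{z-t},$$
with $F_{t_1}=U_*$. Then $\|F_t-U_*\|\le0.01$, and $F_t$ vanishes at the other roots of $\omega$. Therefore
$$\gamma\{t\}=\langle\gamma,F_t\rangle/F_t(t),\qquad\gamma\in T_\omega.\tag{4.8}$$
At the roots of $\pi_2$ we have $F_t(t)<0$. At the atoms of $\mu$,
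$$\mu_iF_{t_i}(t_i)=r\,q_{\pi_1\pi_2}(t_i)/q(t_i)>10L.$$

The vector $v=P_{\pi_1\pi_2}\delta_{t_1}/U_*(t_1)$ lies in $T_\omega$. By (4.3), $\|v-U_*\|\le0.02$, so $1/2\le\langle v,F_t\rangle\le2$ for every root $t$. By (4.8), the measure $\nu=\mu-4Lv$ satisfies
$$\nu\{t\}\ge2L/|F_t(t)|\quad\text{at every root }t\text{ of }\omega.\tag{4.9}$$
Also $\|\nu-Q\|\le CL$. Set
$$Q^\circ=\nu/2+(1-\nu(\Theta)/2)\,Q,\qquad T=\{\gamma\in T_\omega:\gamma(\Theta)=0\}.$$
Claim 1 follows from (4.2), the bound $L\le c\sqrt n$, and $k\le k_1$.

By (4.8) and (4.9), claim 3 holds as soon as $M(Z)\ge M_1(Z):=\max_t|\langle P_TZ,F_t\rangle|$. For consecutive roots $t<t'$,
$$F_{t'}-F_t=(t'-t)\,F_{t'}/(z-t),$$
and this has norm at most $2A(t'-t)$. Telescoping gives $M_1(Z)\le\sum_j|\langle Z,b_j\rangle|$ for fixed vectors $b_j$ with $\sum_j\|b_j\|\le2$.

**Step 5. The remaining directions.** Let $\omega_+=(z-t_1)\omega=\pi^2\pi_2/\pi_1$, and let $a_j$ be the vectors in (4.3) for $\omega_+$. The projection $P'=I-P_T-P_{\omega_+}$ has rank at most two. Define
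$$M(Z)=M_1(Z)+\|P'Z\|+\sum_j(j+1)|\Theta|^j|\langle Z,a_j\rangle|.$$
This satisfies claims 2 and 3.

Suppose $M(Z)\le L$, and let $\Delta=Q'-\tilde Q$. Claim 3 gives $0\le\tilde Q\le2Q^\circ$. Since $U_{\pi^2}$ vanishes on the support of $\mu$,
$$\int U_{\pi^2}\,d|\Delta|\le\|\Delta\|+2\int U_{\pi^2}\,d\tilde Q\le\|\Delta\|+4\|Q^\circ-\mu\|\le\|\Delta\|+CL.$$
The function $H=U_{\omega_+}\pi_1/\pi_2$ belongs to $\mathcal H_{\pi^2}$ and has norm at most $1.01$. So $|H|\le2U_{\pi^2}$. By (4.7),
$$z^jU_{\omega_+}=H\Big(z^j+\sum_i\beta_i\frac{z^j-t_i^j}{z-t_i}\Big)+\sum_i\beta_it_i^j\,\frac H{z-t_i}.$$
The bracket is at most $(j+1)|\Theta|^j$ in absolute value on $\Theta$. The last sum has norm at most $|\Theta|^j$ by (H2). Hence
$$\Big|\int\theta^jU_{\omega_+}\,d\Delta\Big|\le C(j+1)|\Theta|^j(L+\|\Delta\|).$$
By (4.3),
$$\langle Z-P_TZ,\Delta\rangle=\langle P'Z,\Delta\rangle+\sum_j\langle Z,a_j\rangle\int\theta^jU_{\omega_+}\,d\Delta,$$
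and claim 4 follows. $\square$

### 4.3 Proof of Proposition 3.1

We always have $\|Q'-Q\|_R\le C\sqrt n$ for $Q'\in\mathcal P$. In model (G) this follows from (5.1), and in model (P) from Lemma 5.5(a). If $L>n^{1/40}$, we may therefore take $T=\{0\}$, $Q^\circ=Q$ and $\mathcal A_L$ the whole space. So assume $L_0\le L\le n^{1/40}$. In particular, $n$ is as large as we wish.

**Step 1. Common part.** Except in Step 3, we apply Proposition 4.1 and construct a standard sum $Z$ in a finite-dimensional subspace of $\mathcal H$. Put $Z_T=P_TZ$. Lemma 5.1 and claim 2 of Proposition 4.1 give $\|M(Z)\|_p\le C_p$. Lemma 5.1 also bounds the $p$th moment of $\|Z_T\|/\sqrt{\kappa_n}$ by $C_p$. We may therefore include in $\mathcal A_L$ the conditions
$$M(Z)\le\sqrt L,\qquad\|Z_T\|\le L\sqrt{\kappa_n}.$$
Then $Q/8\le\tilde Q\le2Q^\circ$. Claims 2 and 3 of Proposition 4.1, applied to $\Gamma$, prove part 2 of Proposition 3.1 for large $L_0$.

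Write $Y=\tilde Q-Q$. For $Q'\in\mathcal P$ and $\Delta=Q'-\tilde Q$, claims 1 and 4 give
$$\langle Z-Y,\Delta\rangle\le C\sqrt{KL}\,(L+\|\Delta\|)+CL\|\Delta\|.\tag{4.10}$$

**Step 2. Model (G).** Here $\|\cdot\|=\|\cdot\|_Q$, so part 1 holds. Use the notation of Lemma 5.3, and let $\Pi$ be the projection in $L^2(h_Q)$ onto the span of $\eta_0,\dots,\eta_J$. Define $Z$ by
$$\langle Z,b\rangle=n(\mathbb E_n-\mathbb E)\,\Pi(b/\lambda).$$
Its covariance is at most $I$, and its summands have norm at most $(W(X_i)+\mathbb EW)/\sqrt n$. So it is a standard sum.

Suppose $\|Q'-Q\|\le n^{1/20}$, and put $u=h_{Q'}/h_Q-1$. Then $\|u\|_{L^2(h_Q)}\le n^{-9/20}$, and Lemma 5.3 gives
$$\begin{aligned}\Big|\sum_iu(X_i)-\langle Z,Q'-Q\rangle\Big|&\le n^{-2}\sum_{j>J}s_j\,|(\mathbb E_n-\mathbb E)(\eta_j-\Pi\eta_j)|,\\ \Big|\sum_iu(X_i)^2-\|Q'-Q\|^2\Big|&\le4n^{1/10}\sum_{j,l}s_js_l\,|(\mathbb E_n-\mathbb E)\eta_j\eta_l|,\\ \sum_i|u(X_i)|^3&\le8n^{-7/20}\,\mathbb E_nW^3.\end{aligned}$$
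The right sides do not depend on $Q'$. By Lemma 5.3 and the Marcinkiewicz–Zygmund inequality, their $L^p$ norms are at most $C_pn^{-1/4}$. We may therefore include in $\mathcal A_L$ the condition that all three are at most $1/8$. Then $\max_i|u(X_i)|\le1/2$, and Taylor's formula gives, for all such $Q'$,
$$\big|\ell_n(Q')-\ell_n(Q)-\langle Z,Q'-Q\rangle+\tfrac12\|Q'-Q\|^2\big|\le1.$$

This applies to $\tilde Q$ and to every $Q'$ with $\|Q'-\tilde Q\|=L^{3/2}$. For such $Q'$, (4.10) gives
$$\ell_n(Q')-\ell_n(\tilde Q)\le\langle Z-Y,\Delta\rangle-\tfrac12\|\Delta\|^2+2\le CL^{5/2}-\tfrac12L^3<0.$$
Since $\ell_n$ is concave, $\|\hat Q-\tilde Q\|\le L^{3/2}$. This proves part 3.

**Step 3. Model (P) with $\bar\theta<1/\log n$.** For large $L_0$ this case arises only with $R=\delta_{\theta_*}$. Let $N(x)$ be the number of observations equal to $x$. Write $\lambda',\hat\lambda,\tilde\lambda,\lambda^\circ$ for $n$ times the mixture densities of $Q',\hat Q,\tilde Q,Q^\circ$. Put $\mathrm{kl}(a,b)=a\log(a/b)-a+b$. Since $\mathrm{kl}(a,b)\ge(\sqrt a-\sqrt b)^2$,
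$$a\log\frac{b'}b-(b'-b)=\mathrm{kl}(a,b)-\mathrm{kl}(a,b')\le2\,\mathrm{kl}(a,b)-\tfrac12(\sqrt{b'}-\sqrt b)^2.\tag{4.11}$$

Sum this over $x$ with $(a,b,b')=(N,\lambda,\hat\lambda)$. The left side sums to $\ell_n(\hat Q)-\ell_n(Q)\ge0$. Hence
$$\sum_x(\sqrt{\hat\lambda}-\sqrt\lambda)^2\le4\Xi,\qquad\Xi=\sum_x\mathrm{kl}(N,\lambda).$$
Lemma 5.5(c) gives $\|\Xi\|_p\le C_p\log n$. Since $\lambda(1)\le Cn\bar\theta$ and $\hat\lambda(1)\le2\lambda(1)+8\Xi$, Lemma 5.5(d) gives
$$\|\hat Q-Q\|_R^2\le C\,\Xi\,(\bar\theta+\Xi/n).$$
All moments of the right side are bounded. Take $T=\{0\}$, $Q^\circ=Q$ and $\mathcal A_L=\{\|\hat Q-Q\|_R\le L\}$.

**Step 4. Model (P) with $\bar\theta\ge1/\log n$: the weight and the event.** The integer $K$ of Lemma 5.4 does not depend on $V$. Put
$$\Lambda=KL^3,\qquad x_0=\min\{x:\lambda(x)<\Lambda\},\qquad\mathcal B=\{x:x<x_0\}.$$
Since $\lambda(0)\ge cn$ and $\lambda(1)\ge cn\bar\theta$, we have $x_0\ge2$. Let $V=\lambda$ on $\mathcal B$, and
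$$V(x)=\min\{\Lambda,\,C_0n\bar h(x_0)\}\,\bar h(x)/\bar h(x_0)\quad\text{on }\mathcal B^c.$$
By Lemma 5.5(a), $V$ satisfies (4.1) and $\sum_{\mathcal B^c}V\le C\Lambda$. The same lemma shows that any mixture with $\lambda'(x_0)\le C\Lambda$ has $\lambda'\le CV$ on $\mathcal B^c$. Thus
$$\lambda'(x_0)\le C\Lambda\quad\Longrightarrow\quad\|1_{\mathcal B^c}\lambda'\|\le C\sqrt\Lambda.\tag{4.12}$$
This applies to $\lambda^\circ$, since $\|Q^\circ-Q\|\le CL$, and to $\tilde\lambda\le2\lambda^\circ$.

In what follows, elements of $\mathcal H$ are viewed as functions of $x$. Let $Z=(N-\lambda)1_{\mathcal B}$. By Lemma 5.5(b), $\sum_{\mathcal B}\lambda^{-1/2}\le C\Lambda^{-1/2}$. In particular $\sum_{\mathcal B}\lambda^{1-p/2}\le C$ for $p\ge3$, so $Z$ is a standard sum.

For $x\in\mathcal B$, both $Z(x)/\sqrt{\lambda(x)}$ and $Z_T(x)/\sqrt{\lambda(x)}$ have the form $\langle Z,b\rangle$ with $\|b\|\le1$. Their moments are therefore bounded. Using also $\|Q^\circ-Q\|\le CL$ and Lemma 5.5(c), we may include in $\mathcal A_L$ the conditions
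$$\sqrt\Lambda\sum_{\mathcal B}\frac{Z^2+Y^2}{\lambda^{3/2}}\le CL^2,\qquad\sum_{\mathcal B^c}\mathrm{kl}(N,\lambda)\le L\log\Lambda.\tag{4.13}$$
The first implies $(Z^2+Y^2)/\lambda^2\le C/L$ on $\mathcal B$. So $N/\lambda$ and $\tilde\lambda/\lambda$ lie in $[3/4,5/4]$ there.

Claim 3 of Proposition 4.1 and (4.12) give
$$\|1_{\mathcal B^c}Y\|\le CL+L^{-1/2}\|1_{\mathcal B^c}\lambda^\circ\|\le C\sqrt{\Lambda/L}.\tag{4.14}$$
Next, $N\le2\lambda+2\,\mathrm{kl}(N,\lambda)$, and $\tilde\lambda\ge\lambda/8$ gives $\log(\lambda/\tilde\lambda)\le\min(\log8,\,8|Y|/\lambda)$. Hence
$$\mathrm{kl}(N,\tilde\lambda)\le C\,\mathrm{kl}(N,\lambda)+C|Y|.$$
By (4.13), (4.14) and Cauchy–Schwarz,
$$\sum_{\mathcal B^c}\mathrm{kl}(N,\tilde\lambda)\le C\Lambda/\sqrt L.\tag{4.15}$$

**Step 5. The likelihood comparison.** For $Q'\in\mathcal P$ put $d=\sqrt{\lambda'}-\sqrt{\tilde\lambda}$ and $\Delta=\lambda'-\tilde\lambda$. If $\sum d^2\le\Lambda$, then $|\Delta|\le4|d|\sqrt\lambda$ on $\mathcal B$, and $\lambda'(x_0)\le C\Lambda$. So (4.12) gives $\|\Delta\|\le C\sqrt\Lambda$.

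We claim that, on $\mathcal A_L$,
$$\sum_x(\sqrt{\hat\lambda}-\sqrt{\tilde\lambda})^2<\Lambda.\tag{4.16}$$
Otherwise some $Q'$ on the segment from $\tilde Q$ to $\hat Q$ has $\sum d^2=\Lambda$. By concavity, $\ell_n(Q')\ge\ell_n(\tilde Q)$.

On $\mathcal B$, the inequality $\log y\le2(\sqrt y-1)$ gives
$$N\log\frac{\lambda'}{\tilde\lambda}-\Delta\le\frac{\Delta(N-\tilde\lambda)}{\tilde\lambda}-\frac N{\tilde\lambda}\,d^2.$$
On $\mathcal B^c$ use (4.11) and (4.15). Summing over $x$, with $\sum\Delta=0$,
$$\frac\Lambda2\le\sum_{\mathcal B}\frac{\Delta(N-\tilde\lambda)}{\tilde\lambda}+\frac{C\Lambda}{\sqrt L}.$$
The sum on the right equals
$$\langle Z-Y,\Delta\rangle+\langle1_{\mathcal B^c}Y,\Delta\rangle-\sum_{\mathcal B}\frac{\Delta(Z-Y)Y}{\lambda\tilde\lambda}.$$
By (4.10) and (4.14), the first two terms are at most $C\Lambda/\sqrt L$. By (4.13), the last is at most
$$C\|\Delta\|\sum_{\mathcal B}(Z^2+Y^2)\lambda^{-3/2}\le CL^2$$
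in absolute value. Thus $\Lambda/2\le C\Lambda/\sqrt L$, which is false for large $L_0$. This proves (4.16).

**Step 6. Passing to $\|\cdot\|_R$.** Suppose $R=\delta_{\theta_*}$. Then $\|\cdot\|_R\le C\|\cdot\|$ by (4.1), which gives part 1. Since $1\in\mathcal B$, both $\tilde\lambda(1)$ and $\hat\lambda(1)$ are at most $C\lambda(1)\le Cn\bar\theta$. Lemma 5.5(d) and (4.16) give
$$\|\hat Q-\tilde Q\|_R^2\le C\Lambda\bar\theta\le CL^3.$$

Suppose instead that $R=Q$ and $\bar\theta\ge\theta_0$, so that $\Lambda\le CL^3$. The norms $\|\cdot\|_Q$ and $\|\cdot\|$ agree on $\mathcal B$. Let $\lambda'$ be one of $\lambda,\lambda^\circ,\tilde\lambda,\hat\lambda$. Then $\lambda'\le C\lambda$ at $x_0-1$, and hence also at $x_0$ by Lemma 5.5(a). That lemma also gives
$$(\lambda'^2/\lambda)(x+1)\le\frac C{x+1}\,(\lambda'^2/\lambda)(x).$$
Consequently $\sum_{\mathcal B^c}\lambda'^2/\lambda\le C\lambda(x_0)\le C\Lambda$. This bounds $\|Q^\circ-Q\|_Q$ and $\|\hat Q-\tilde Q\|_Q$ by $CL^{3/2}$.

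Finally, a unit vector $\gamma\in T$ has $|\gamma|\le CQ^\circ$, by claims 2 and 3 of Proposition 4.1. Hence $\|\gamma\|_Q\le CL^{3/2}$. $\square$

### 4.4 Proof of Corollary 3.1

**Upper bound.** Let $\Delta=h_{Q'}-h_Q$ with $\chi^2(h_{Q'}\|h_Q)\le1/n$. By Lemma 5.3, the coefficients of $Q'-Q$ satisfy $|\alpha_j|\le C^J4^{-j}n^{-1/2}$ for all $j$. We have
$$\int e^{izx}\Delta(x)\,dx=e^{-z^2/2}\sum_j\alpha_j(iz)^j/\sqrt{j!}.$$
Taking $z=t\mp i$ shows that the Fourier transforms of $e^{\pm x}\Delta$ are at most $C^Jn^{-1/2}e^{-t^2/4}$. Also
$$\|e^{\pm x}\Delta\|_{L^2}^2\le n^{-1}\sup_xe^{2|x|}h_Q(x)\le C/n.$$
Invert the transforms, using Cauchy–Schwarz on $|t|\le C\sqrt J$ and the pointwise bound elsewhere. This gives
$$|\Delta(x)|\le Ce^{-|x|}\kappa_n^{1/4}n^{-1/2}.$$
Apply Theorem 3.3 with $\psi=\phi(x-\cdot)$ and $p=q$, and integrate over $x$.

**Lower bound.** By Lemma 5.2(a) we may assume that $n$ is large. Let $Q_0$ be uniform on $\Theta$, so that $h_{Q_0}\ge c\phi$. Put $m=\lfloor\kappa_n/2\rfloor$, so that $m!\le\sqrt n$.

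For $1\le j\le m$, let $\gamma_j$ have a polynomial density of degree at most $2m$ with respect to $Q_0$, and moments
$$\int\theta^l\,d\gamma_j=\sqrt{j!}\,1\{l=j\},\qquad0\le l\le2m.$$
The orthonormal Legendre polynomials of degree at most $2m$ have coefficients and sup norms at most $C^m$. Expanding in them gives $|\gamma_j|\le C^m\sqrt{m!}\,Q_0$. Thus $h_{\gamma_j}=\phi\,(\mathsf H_j+r_j)$, where $\mathsf H_j$ is the orthonormal Hermite polynomial and
$$\|r_j\|_{L^2(\phi)}\le C^m\sqrt{m!/(2m)!}\le1/m.$$

For small $c$, the measures $cn^{-1/2}\gamma_j$ satisfy the hypotheses of Lemma 5.2(b) with $\mathcal S=\mathcal P$. By fact (F4) below, the associated Gaussian measure $\Gamma$ has
$$\mathbb E\|h_\Gamma\|_{L^q}\ge c\,\mathbb E\int_{-1}^1|h_\Gamma|\ge\frac c{\sqrt n}\Big\{\int_{-1}^1\Big(\sum_{j=1}^m\mathsf H_j^2\Big)^{1/2}-C\Big\}\ge\frac{c\,m^{1/4}}{\sqrt n}.\qquad\square$$

## 5 Auxiliary results

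### 5.1 Auxiliary lemmas

We use four published facts.

- **(F1)** For independent random vectors $\xi_i$ and a seminorm $\mathsf N$, $\|\mathsf N(\sum\xi_i)\|_p\le C_p\{\mathbb E\mathsf N(\sum\xi_i)+\|\max_i\mathsf N(\xi_i)\|_p\}$ (Ledoux and Talagrand, 1991, Theorem 6.20).
- **(F2)** For a centered Gaussian vector $\Gamma$ with $\mathbb E\mathsf N(\Gamma)>0$, $\mathbb P\{\mathsf N(\Gamma)\le c\,\mathbb E\mathsf N(\Gamma)\}\le1/2$ with a universal $c$ (ibid., Chapter 3).
- **(F3)** Any two closed symmetric convex sets are nonnegatively correlated under a centered Gaussian measure (Royen, 2014).
- **(F4)** The orthonormal Hermite polynomials satisfy $\|\mathsf H_j\|_{L^p(\phi)}\le(p-1)^{j/2}$ for $p\ge2$ (Janson, 1997, Chapter 5). For large $m$, $\sum_{j=1}^m\mathsf H_j^2\ge c\sqrt m$ on $[-1,1]$, by their asymptotics on compact sets (Szegő, 1975, Section 8.22).

**Lemma 5.1.** *Let $Z$ be a standard sum and $\Gamma$ a standard Gaussian in the same space. Then $\|\mathsf N(Z)\|_p\le C_p\,\mathbb E\mathsf N(\Gamma)$ for every seminorm $\mathsf N$.*

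**Lemma 5.2.** *Let $\mathcal S\subset\mathcal P$ and $Q_0\in\mathcal P$.*

*(a) If $Q_0,Q_1\in\mathcal S$ and $\|Q_1-Q_0\|_{Q_0}\le1$, then $\mathfrak M_n(\Psi,\mathcal S)\ge c\|Q_1-Q_0\|_\Psi$.*

*(b) Let $y\mapsto\gamma_y$ be a linear map from $\mathbb R^d$ to zero-mass signed measures, with $\|\gamma_y\|_{Q_0}\le|y|$. Let $\Gamma=\gamma_y$ with $y$ standard Gaussian. If*
$$\mathbb P\big(|\Gamma|\le Q_0/2,\ Q_0+\Gamma\in\mathcal S\big)\ge0.99,$$
*then $\mathfrak M_n(\Psi,\mathcal S)\ge c\,\mathbb E\|\Gamma\|_\Psi$.*

The next lemma is a Hermite truncation of a kind often used for Gaussian mixtures; see, for example, Han, Shen and Wu (2026).

**Lemma 5.3.** *In model (G), let $h=h_Q$ and $\eta_j=\phi\mathsf H_j/h$. There are $J\le C\kappa_n$ and positive numbers $s_j$, equal to $C^{j+1}$ for $j\le J$ and to $(j!)^{-1/4}$ for $j>J$, with the following properties.*

*(a) $\sum_js_j\|\eta_j\|_{L^p(h)}\le C_pn^{1/100}$ for every $p$.*

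*(b) With $W=\sum_js_j|\eta_j|$, every $u$ in the span of $\eta_0,\dots,\eta_J$ satisfies $|u|\le\|u\|_{L^2(h)}W$.*

*(c) If $|\gamma|(\Theta)\le2$, then $u=h_\gamma/h=\sum_j\alpha_j\eta_j$, where $\alpha_j=\int\theta^jd\gamma/\sqrt{j!}$. Moreover, $|\alpha_j|\le s_j\|u\|_{L^2(h)}$ for $j\le J$, and $|\alpha_j|\le s_jn^{-3}$ for $j>J$.*

**Lemma 5.4.** *Properties (H1)–(H3) hold. In model (P), $K$ can be chosen to depend only on the model and $\bar\theta$.*

**Lemma 5.5.** *In model (P), let $\lambda=nh_Q$ and $\lambda'=nh_{Q'}$.*

*(a) We have $\lambda\le C_0n\bar h$ and*
$$\frac{\bar\theta}{C_0}\,\frac{\lambda(x)}{w(x)}\le\frac{\lambda(x+1)}{w(x+1)}\le\theta_*\frac{\lambda(x)}{w(x)}.$$
*In particular, $\lambda/\bar h$ is nonincreasing and $\lambda(x+1)\le B\theta_*\lambda(x)/(x+1)$.*

*(b) For each $s>0$, at most $C$ integers $x$ have $s\le\lambda(x)<2s$.*

*(c) For $s\ge1$, $\big\|\sum_{x:\lambda(x)\le s}\mathrm{kl}(N(x),\lambda(x))\big\|_p\le C_p\log(2s)$.*

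*(d) With $R=\delta_{\theta_*}$,*
$$\|Q'-Q\|_R^2\le C\,\frac{\lambda(1)+\lambda'(1)}n\sum_x(\sqrt{\lambda'}-\sqrt\lambda)^2.$$

### 5.2 Proofs of lemmas

**Proof of Lemma 5.1.** The Lipschitz constant $l$ of $\mathsf N$ is at most $\sqrt{\pi/2}\,\mathbb E\mathsf N(\Gamma)$. Let $\Phi(y)=\mathbb E\mathsf N(y+\Gamma)$, so that $\Phi\ge\mathsf N$. Gaussian integration by parts bounds the third derivative of $\Phi$ in direction $a$ by $Cl\|a\|^3$.

Following Lindeberg, replace the summands of $Z$ one at a time by Gaussian vectors with the same covariance. The total change in $\mathbb E\Phi$ is at most $Cln\,\mathbb E\|\xi\|^3\le Cl$. The resulting Gaussian sum has covariance at most $I$. Hence $\mathbb E\mathsf N(Z)\le2\,\mathbb E\mathsf N(\Gamma)+Cl$. For $p\ge3$ we have $\|\max_i\mathsf N(\xi_i)\|_p\le C_pl$, and (F1) completes the proof. $\square$

**Proof of Lemma 5.2.** In (a), the two product laws have $\chi^2$ divergence at most $e-1$, hence total variation distance below $2/3$. Le Cam's two-point bound applies.

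For (b), we first extend the model to all $y\in\mathbb R^d$. Put $h_0=h_{Q_0}$ and $u_y=h_{\gamma_y}/h_0$. Let $\zeta$ be a smooth function with $\zeta(u)=u$ for $|u|\le1/2$, with $|\zeta|\le3/4$, and with bounded first two derivatives. Define
$$p_y=\frac{h_0\,(1+\zeta(u_y))}{1+\int\zeta(u_y)h_0}.$$
Then $p_y\le7h_0$, and $p_y=h_{Q_0+\gamma_y}$ whenever $|\gamma_y|\le Q_0/2$. Draw $y$ standard Gaussian and then draw the sample from $p_y$.

We claim that, for a constant $\beta$, the event
$$\mathcal E=\Big\{\sup_{|a|=1}\sum_iu_a(X_i)^2\le\beta\Big\}$$
has probability at least $0.9$ under every $p_y$.

In model (P), put $\lambda_0=nh_0$. The supremum is at most $\max_xN(x)/\lambda_0(x)$. Markov's and Chebyshev's inequalities give
$$\mathbb P\{N(x)>\beta\lambda_0(x)\}\le\min\Big\{7\lambda_0(x),\ \frac7{(\beta-7)^2\lambda_0(x)}\Big\}.$$
By Lemma 5.5(b), the sum over $x$ is $O(1/\beta)$.

In model (G), each $\Gamma(E)$, for Borel $E\subset\Theta$, is Gaussian and lies in $[-1/2,1/2]$ with probability at least $0.99$. Its standard deviation is thus at most $1/2$, and so $|\gamma_a|(\Theta)\le1$ for unit $a$. By Lemma 5.3 at $Q_0$, the supremum is at most
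$$7+4\sum_{j,l}s_js_l\,|(\mathbb E_n-\mathbb E_{p_y})\eta_j\eta_l|,$$
which has bounded expectation. This proves the claim.

In a unit direction $a$, the second derivative in $y$ of $\sum_i\log p_y(X_i)$ is at least
$$-C\sum_iu_a(X_i)^2-Cn\int u_a^2h_0.$$
So on $\mathcal E$ there is a constant $\beta'$ such that the posterior density, recentered at any point $y_0$, has the form $e^{-\beta'|y|^2/2}\varphi(y)$ with $\varphi$ log-convex.

Let $\mathcal C$ be closed, symmetric and convex. Replacing $\varphi$ by its even part changes neither the total integral nor the integral over $\mathcal C$. The even part has symmetric convex sublevel sets. Applying (F3) to these sets and integrating over the level shows that the posterior probability of $y_0+\mathcal C$ is at most $N(0,I/\beta')(\mathcal C)$.

Assume $\mathbb E\|\Gamma\|_\Psi>0$, and take $\mathcal C=\{y:\|\gamma_y\|_\Psi\le r\}$ with $r=c\,\mathbb E\|\Gamma\|_\Psi$. By (F2), that probability is at most $1/2$. Extend $\Psi$ affinely to signed measures of mass one. For any estimate $\tilde\Psi$, the set
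$$\{y:\|\tilde\Psi-\Psi(Q_0+\gamma_y)\|\le r/2\}$$
lies in a translate of $\mathcal C$. The error therefore exceeds $r/2$ with probability at least $0.45$. Discarding the exceptional values of $y$, which have probability at most $0.01$, gives $\mathfrak M_n(\Psi,\mathcal S)\ge0.22\,r$. $\square$

**Proof of Lemma 5.3.** We have
$$e^{-\theta_*|x|-\theta_*^2/2}\le h(x)/\phi(x)\le e^{\theta_*|x|}.\tag{5.1}$$
With (F4) and Hölder's inequality, this gives $\|\mathsf H_j\|_{L^2(h)}\le C^{j+1}$ and $\|\eta_j\|_{L^p(h)}\le C_p^{j+1}$. Since $\int\eta_j\mathsf H_l\,h=1\{j=l\}$, any $u=\sum\alpha_j\eta_j$ has $|\alpha_j|\le C^{j+1}\|u\|_{L^2(h)}$. This proves (b).

The expansion in (c) is the Hermite generating function, and it gives $|\alpha_j|\le2\theta_*^j/\sqrt{j!}$. This is at most $n^{-3}(j!)^{-1/4}$ for $j>J=\lceil C\kappa_n\rceil$. Finally, $C_p^J=n^{o(1)}$ gives (a). $\square$

**Proof of Lemma 5.4.**

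*Property (H1).* It suffices to show that the matrix of inner products between spanning families of $T_\omega$ and $T_{\omega'}$ is nonsingular whenever $\deg\omega=\deg\omega'=m$. By the Cauchy–Binet formula, its determinant is an integral over $x_1<\dots<x_m$ of a product of two determinants, against a positive weight.

In model (G), $T_\omega$ is spanned by the functions $\phi(x)x^ie^{tx}$, with $t$ a root and $i$ below its multiplicity. These form a Chebyshev system on $\mathbb R$, so each determinant has a constant nonzero sign.

In model (P), let $t_1,\dots,t_m$ be the roots, and use the divided differences of $F/g$ at $t_1,\dots,t_j$, for $j\le m$. Each determinant is then a Schur polynomial in the roots. It is nonnegative, and it equals $1$ at $(x_1,\dots,x_m)=(0,\dots,m-1)$.

*Property (H2) in model (G).* Write $F(\theta)=\int b(x)\phi(x-\theta)\,dx$, so that $n\|F\|^2=\int b^2h$ with $h=h_Q$. If $F(t)=0$, integration by parts shows that $F/(z-t)$ corresponds to
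$$b_1(x)=\int_x^\infty b(y)\frac{\phi(y-t)}{\phi(x-t)}\,dy=-\int_{-\infty}^xb(y)\frac{\phi(y-t)}{\phi(x-t)}\,dy.$$
For $s\ge0$ we have $h(x)/h(x+s)\le e^{s(x+\theta_*)+s^2/2}$. Hence, for $x\ge0$,
$$|b_1\sqrt h|(x)\le\int_0^\infty|b\sqrt h|(x+s)\,e^{-s(x-3\theta_*)/2-s^2/4}\,ds.$$
A symmetric bound holds for $x\le0$. Normalize $\|b\sqrt h\|_{L^2}=1$. Then $|b_1\sqrt h|\le C$ everywhere. For $\varrho>3\theta_*$, the $L^2$ norm of $b_1\sqrt h$ on $\{|x|>\varrho\}$ is at most $4/(\varrho-3\theta_*)$.

Suppose that no $K$ works uniformly in $Q$. Then there are $Q_j$, $t_j$ and normalized $b^{(j)}$ violating (H2), whose functions $F_j$ have at least $j$ zeros. Along a subsequence, $Q_j$ and $t_j$ converge, and $b^{(j)}\sqrt{h_{Q_j}}$ converges weakly in $L^2$. By (5.1), $F_j$ then converges locally uniformly on $\mathbb C$. Hurwitz's theorem forces the limit to vanish identically, so the weak limit is zero. The formula for $b_1$ now shows that $b_1^{(j)}\sqrt{h_{Q_j}}\to0$ pointwise. By the two bounds above, it tends to zero in $L^2$, a contradiction.

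*Property (H2) in model (P).* Write $F/g=\sum_xc_xz^x$. Then $\|F\|^2=\sum_xv_x^2c_x^2$, where $v_x=\sqrt{V(x)}/(nw(x))$. By (4.1),
$$v_{x+1}^2/v_x^2\ge c\bar\theta(x+1).\tag{5.2}$$
If $F(t)=0$, the quotient $F/(g\,(z-t))$ has coefficients $a_x=\sum_{j\ge0}t^jc_{x+1+j}$. Let $\varrho=\theta_*+2/A$. Choose $x_1\le C/\bar\theta$ such that $v_{x+1}\ge\varrho v_x$ for $x\ge x_1$. Minkowski's inequality gives
$$\Big(\sum_{x\ge x_1}v_x^2a_x^2\Big)^{1/2}\le\frac{\|F\|}{\varrho-\theta_*}=\frac A2\|F\|.$$

The quotient has at least $m=K-1$ zeros, so its interpolating polynomial at $m$ of them vanishes. By Newton's formula, the coefficient of $z^x$ in the interpolant of $z^y$ has absolute value at most
$$\sum_j\binom yj\binom jx\theta_*^{y-x}\le3^y\theta_*^{y-x}.$$
Therefore $|a_x|\le\sum_{y\ge m}3^y\theta_*^{y-x}|a_y|$ for $x<m$.

By (5.2) and the inequality $s^j/j!\le e^s$, we have $v_x\le e^{C/\bar\theta}(6\theta_*)^{x-y}v_y$ for $y\ge x$. If $m\ge x_1$, it follows that
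$$\sum_{x<x_1}v_x|a_x|\le e^{C/\bar\theta}\,6^{x_1}\,2^{1-m}\sup_{y\ge m}v_y|a_y|.$$
For $K=2\lceil C/\bar\theta\rceil$ with $C$ large, this is at most $A\|F\|/2$.

*Property (H3).* Let $F$ be a unit vector in $\mathcal H_{z^{2k}}$. In model (G), (5.1) gives $|F(z)|\le C\sqrt n\,e^{C|z|^2}$. Schwarz's lemma on $|z|\le\sqrt k$ then gives $|F|\le C\sqrt n\,(C/k)^k$ on $\Theta$. In model (P), the first $2k$ coordinates of $F$ vanish, so
$$\Big(\int|F|\,dQ\Big)^2\le\sum_{x\ge2k}\lambda(x)\le n\sum_{x\ge2k}\frac{(B\theta_*)^x}{x!}.$$
Both bounds are at most $1$ for $k=\lceil C\kappa_n\rceil$. $\square$

**Proof of Lemma 5.5.** The sequence $\lambda(x)/w(x)=n\int g(\theta)\theta^x\,dQ$ is log-convex. Its successive ratios are at most $\theta_*$. The first ratio is at least $\bar\theta/C_0$, because $g$ is decreasing. This proves (a). Part (b) follows because $\lambda(x+1)\le\lambda(x)/2$ for $x\ge2B\theta_*$.

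For (c), if $\lambda\ge1$ then $\mathrm{kl}(N,\lambda)\le(N-\lambda)^2/\lambda$, whose $L^p$ norm is at most $C_p$. If $0<\lambda<1$ then $\mathrm{kl}(N,\lambda)\le\lambda+N^2\log(e/\lambda)$, whose $L^p$ norm is at most $C_p\lambda^{1/p}\log(e/\lambda)$. Sum over $x$ using (b).

For (d), put $\Delta=\lambda'-\lambda$. Since $(\lambda+\lambda')/\bar h$ is nonincreasing,
$$\sum_{x\ge1}\frac{\Delta^2}{\bar h}\le2\,\frac{\lambda(1)+\lambda'(1)}{\bar h(1)}\sum_x(\sqrt{\lambda'}-\sqrt\lambda)^2.$$
Finally, $\Delta(0)=-\sum_{x\ge1}\Delta(x)$, so $\Delta(0)^2\le\sum_{x\ge1}\Delta^2/\bar h$ by Cauchy–Schwarz. $\square$

## References

Acharya, J., Das, H., Orlitsky, A. and Suresh, A. T. (2017). A unified maximum likelihood approach for estimating symmetric properties of discrete distributions. *ICML*.

Cai, T. T. and Low, M. G. (2015). A framework for estimation of convex functions. *Statistica Sinica* 25.

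Chen, J. and Wu, Y. (2026). Sharp regret-Hellinger bounds for Gaussian empirical Bayes via polynomial approximation. arXiv:2605.02070.

Donoho, D. L. and Liu, R. C. (1991). Geometrizing rates of convergence, II and III. *Annals of Statistics* 19.

Ghosal, S. and van der Vaart, A. W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. *Annals of Statistics* 29.

Goldfeld, Z., Greenewald, K., Niles-Weed, J. and Polyanskiy, Y. (2020). Convergence of smoothed empirical measures with applications to entropy estimation. *IEEE Transactions on Information Theory* 66.

Han, F., Miao, Z. and Shen, Y. (2023). Nonparametric mixture MLEs under Gaussian-smoothed optimal transport distance. *IEEE Transactions on Information Theory* 69.

Han, Y., Shen, Y. and Wu, Y. (2026). Self-regularization and structural adaptation of NPMLE for Gaussian mixture models in all dimensions. arXiv:2610.40566.

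Hitt, D. (1988). Invariant subspaces of $H^2$ of an annulus. *Pacific Journal of Mathematics* 134.

Hundrieser, S. and Manole, T. (2026). Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance. arXiv:2610.30109.

Janson, S. (1997). *Gaussian Hilbert Spaces*. Cambridge University Press.

Jung, J. and Gao, C. (2026). Sharp inequalities between total variation and Hellinger distances for Gaussian mixtures. arXiv:2602.03202.

Karlin, S. and Studden, W. J. (1966). *Tchebycheff Systems*. Interscience.

Kiefer, J. and Wolfowitz, J. (1956). Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. *Annals of Mathematical Statistics* 27.

Lambert, D. and Tierney, L. (1984). Asymptotic properties of maximum likelihood estimates in the mixed Poisson model. *Annals of Statistics* 12.

Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer.

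Lim, K. and Han, F. (2024). Smoothed NPMLEs in nonparametric Poisson mixtures and beyond. arXiv:2406.08808.

Miao, Z., Kong, W., Vinayak, R. K., Sun, W. and Han, F. (2024). Fisher–Pitman permutation tests based on nonparametric Poisson mixtures with application to single cell genomics. *Journal of the American Statistical Association* 119.

Polyanskiy, Y. and Wu, Y. (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

Royen, T. (2014). A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. *Far East Journal of Theoretical Statistics* 48.

Szegő, G. (1975). *Orthogonal Polynomials*, 4th edition. American Mathematical Society.

Teh, A. and Polyanskiy, Y. (2023). Comparing Poisson and Gaussian channels. *IEEE International Symposium on Information Theory*.

Zhang, Y. and Volgushev, S. (2026). Adaptivity of the NPMLE to finitely discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087.
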